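\documentclass{amsart}
\usepackage{amssymb,enumerate}

\newtheorem{THEOREM}{Theorem}
\swapnumbers
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbf R}
\newcommand{\CC}{\mathbf C}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\bp}{\mathbf p}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bt}{\mathbf t}
\newcommand{\bw}{\mathbf w}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Exponentially many helicoidal minimal surfaces of each large genus}
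\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 53A10; Secondary: 49Q05, 53C42}

\begin{abstract}
We prove that for every sufficiently large $g$, there are at least $1.1^g$ complete, properly embedded minimal surfaces in $\RR^3$ with genus $g$ and one end, no two of which are similar. Each is asymptotic to a helicoid and contains its axis and one of its horizontal lines. The surfaces are obtained by inserting small catenoids and Costa--Hoffman--Meeks surfaces between the sheets of a helicoid or of a genus-one helicoid.
\end{abstract}

\maketitle

Let $M$ be a complete, non-flat, properly embedded minimal surface in $\RR^3$ with one end and finite genus $g$. If $g=0$, then $M$ is a helicoid, by a theorem of Meeks and Rosenberg \cite{MR}. In general $M$ is asymptotic to a helicoid, by work of Bernstein--Breiner \cite{BB} and Meeks--P\'erez \cite{MP}, and it is called a \emph{genus-$g$ helicoid}. Hoffman, Karcher and Wei \cite{HKW} found a candidate of genus one. Embedded examples of genus one were constructed by Weber--Hoffman--Wolf \cite{WHW} and by Hoffman--White \cite{HW}, and Ji, Liu, Xie and Yang \cite{JLXY} recently showed that these examples are similar to each other.

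Hoffman, Traizet and White \cite{HTW} proved that genus-$g$ helicoids exist for every $g$. Their theorem provides one surface of each genus, and it has been expected that there are no others (see the introduction of \cite{JLXY}). We show that the number of genus-$g$ helicoids grows at least exponentially:

\begin{THEOREM}\label{MAIN}
For every sufficiently large $g$, there are at least $1.1^g$ genus-$g$ helicoids in $\RR^3$, no two of which are similar. Each of them contains a vertical line and a horizontal line.
\end{THEOREM}

We do not obtain an upper bound, and we do not claim that the base $1.1$ is optimal. The proof does not use the existence theorem of \cite{HTW}. For odd $g$ it uses a computer-verified inequality from \cite{JLXY}; for even $g$ it does not.

We join the sheets of a helicoid by many small minimal surfaces, far from the axis. These behave like charges in a plane, and they have to be placed in equilibrium. The balancing of catenoidal necks goes back to Traizet \cite{T}. In part~II of \cite{HTW} it is used to show that boundedly many necks far from the axis \emph{cannot} balance in the limit of $\RR^3$. Our examples exist because the number of necks is a power of the logarithm of their distance to the axis. Our approximate solutions are in the spirit of linearized doubling \cite{KM}, and our reduced area is analogous to the interaction energy of Chu and Stern \cite{CS}. Hauswirth and Pacard \cite{HP} used the Costa--Hoffman--Meeks surfaces as pieces in a gluing construction. The ring that carries most of our genus resembles the desingularized intersections of Kapouleas \cite{K}.

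The paper has two parts. Part~I reduces the construction to finding a critical point of an almost explicit function of finitely many variables. Part~II finds exponentially many critical points. The appendix contains the facts we need about the genus-one helicoid.

\section*{\bf Part I: Inserting small surfaces between the sheets}

\section{Preliminaries}

\subsection*{Conventions}
Throughout, $g$ is large and
\[
 d=g^{1/5},\qquad L=\log d,\qquad \eps=e^{-L^3}.
\]
Positive constants $c$, $C$ do not depend on $g$, and $o(1)$ refers to $g\to\infty$. We write $T$ for any number of the form $e^{CL^2}$. A quantity is \emph{tame} if it is at most $T$, and \emph{negligible} if it is at most $\eps^c$. The product of a tame quantity and a negligible one is negligible.

Points of $\RR^3$ are written $(z,x_3)\in\CC\times\RR$. Let $X$ and $Z$ be the $x_1$-axis and the $x_3$-axis, and let $\rho_X$ and $\rho_Z$ be the half-turns about them. Our helicoidal surfaces and their variations are invariant under both half-turns. We work in the quotient by $\rho_Z$.

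\subsection*{Blocks}
For $q=(-a,a)$, let $\cN_0(q)$ be the vertical catenoid with waist radius $a$. Its bounded Jacobi fields come from translations.

For $1\le\gamma\le37$, consider the Costa--Hoffman--Meeks surface of genus $\gamma$ \cite{HM}. It is embedded, it has three horizontal ends, and we place it so that it contains $X$. By Nayatani \cite{N1,N2} (see also \cite{Mo}), its bounded Jacobi fields all come from translations and from rotation about $Z$. By P\'erez and Ros \cite{PR}, the nearby embedded minimal surfaces with the same topology and horizontal ends then form a six-dimensional analytic manifold, whose tangent space consists of the Jacobi fields of at most logarithmic growth. Hence, up to those four motions, they form a smooth family $\cN_\gamma(q)$. Here $q$ ranges over a cone about $(-1,0,1)$ in the plane $\sum q_l=0$, $\cN_\gamma(\lambda q)=\lambda\cN_\gamma(q)$, and the ends are
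\[
 x_3=q_l\log|z|+h_l(q)+O(|q|^2/|z|).
\]
If the cone is narrow, these surfaces too have only four independent bounded Jacobi fields. We call the surfaces $\cN_\gamma(q)$, $0\le\gamma\le37$, \emph{blocks}.

By the divergence theorem, the part of a block with $|z|\le\rho$ has area
\begin{equation}\label{blockarea}
 \sum_l\Big(\pi\rho^2+\pi q_l(q_l\log\rho+h_l)-\frac\pi2q_l^2\Big)+O(\rho^{-1}\log\rho).
\end{equation}
By the first variation formula, the differential of this area with respect to $q$ is $2\pi\sum q_l\,d(q_l\log\rho+h_l)$, up to an error that vanishes as $\rho\to\infty$. Comparing the two expressions, we see that $\beta_\gamma(q)=\frac12\langle q,h\rangle+\frac14|q|^2$ satisfies
\begin{equation}\label{beta}
 d\beta_\gamma=\langle h,dq\rangle,\qquad
 \beta_\gamma(\lambda q)=\lambda^2\beta_\gamma(q)-\tfrac12\lambda^2|q|^2\log\lambda .
\end{equation}
Since $\rho_X$ preserves the family, $\beta_\gamma(q_1,q_2,q_3)=\beta_\gamma(-q_3,-q_2,-q_1)$.

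\subsection*{The base surface}
Fix a smooth odd function $\varrho$ with $\varrho'>0$, with $\varrho(\sigma)=\sigma$ near $0$, and with $\varrho(\sigma)=e^\sigma$ for $\sigma\ge1$. Let $f$ be a function of $\zeta=\sigma+i\theta$, $\sigma\ge0$. Its \emph{graph} consists of the points $(\varrho(\sigma)e^{i\theta},f(\zeta))$ and their images under $\rho_Z$. Thus $f(\zeta)$ and $f(\zeta+i\pi)$ are the heights of consecutive sheets, and $\rho_X$-invariance means that $f$ is odd in $\theta$. The helicoid $H_0$ is the graph of $\theta$.

Let $\iota\in\{0,1\}$ be the parity of $g$, and let $H_1$ be the genus-one helicoid. We describe surfaces near $H_\iota$ by their displacement $u$ in a fixed transversal direction, which is vertical outside a compact \emph{core}. Near $Z$ we displace within the cylinders $|z|=\text{const}$. There the surface has the form $(re^{i\Theta(r,t)},h(r,t))$, with $\Theta$ and $h$ even in $r$, and its area element is
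\[
 \sqrt{h_t^2+r^2\big(\Theta_t^2+(\Theta_rh_t-\Theta_th_r)^2\big)}\;dr\,dt .
\]
This is the null Lagrangian $h_t$ plus $r^2$ times a smooth integrand. So if we regard $u$ as a function of $(x,t)\in\RR^3\times\RR$ with $r=|x|$, the minimal surface equation is uniformly elliptic and in divergence form. All norms near $Z$ are taken in this sense. Elsewhere outside the core we use the metric $|d\zeta|^2$. Put
\[
 \|u\|_1^2=\int|\nabla u|^2+\int_{\rm core}u^2,\qquad \|u\|=\|u\|_1+\|\nabla u\|_{C^{0,1/2}} .
\]

\begin{lemma}\label{base}
The surface $H_\iota$ contains $X\cup Z$ and has the following properties.
\begin{enumerate}[\upshape(1)]
\item Outside a compact set it is the graph of $f_*=\theta+u_*$, where the derivatives of $u_*$ tend to $0$ at infinity. For bounded $\theta$,
\[
 u_*=-p_0\theta/|\zeta|^2+O(\sigma^{-2}),
\]
and each derivative gains a factor $\sigma^{-1}$ in the error. Here $u_*=0$ and $p_0=0$ if $\iota=0$, and $p_0>0$ if $\iota=1$.
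\item It has no nonzero symmetric Jacobi field with $\|u\|_1<\infty$.
\end{enumerate}
\end{lemma}

For $\iota=0$ this is clear: the second variation is comparable to $\int|\nabla u|^2$, and $u$ is odd in $\theta$. The case $\iota=1$ is proved in the appendix.

Let $\cA(u)$ be the increase in area caused by the displacement $u$, with the term linear in $u$ (a divergence) removed from the integrand. Outside the core the integrand depends only on $\zeta$ and $\nabla u$. For large $\sigma$ it is $\frac12|\nabla u|^2+O(e^{-2\sigma}|\nabla u|^2)$. By a \emph{source} we mean an expression $\operatorname{div}F+F_0$, with $F$ and $F_0$ measured in $L^2\cap C^{0,1/2}$ and $F_0$ supported in the core. Near $u=0$, the first variation of $\cA$ is a smooth map from displacements to sources. The second variation $\cQ_0$ at $0$ is a compact perturbation of a coercive form. By lemma~\ref{base}(2) and the Schauder estimates, it gives an isomorphism from displacements to sources.

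\section{The reduced area}

A \emph{configuration} is a finite set of blocks $\cN_{\gamma_\alpha}(q_\alpha)$ with the following data. Each end of a block is assigned a point $\zeta_j=\sigma_j+i\theta_j$, its \emph{foot}, and the feet of successive ends differ by $i\pi$. We write $\sigma_\alpha$ for their common real part. The foot $\zeta_j$ carries a \emph{charge} $q_j$, the logarithmic growth of its end. Each three-ended block is also assigned an angle of rotation about the vertical.

We require the configuration to be invariant under $\rho_X$, which conjugates the feet and negates the charges. The only blocks equal to their own mirror image will be Costa surfaces $\cN_1(-a,0,a)$ containing $X$. Their angle is fixed.

\begin{definition}\label{admissible}
A configuration is \emph{admissible} if the following hold.
\begin{enumerate}[\upshape(a)]
\item There are at most $d^6$ blocks, $d^{-8}\le|q_\alpha|\le1$, $d-1\le\sigma_\alpha\le d^3$, and $|\theta_j|\le7$.
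\item Each foot $\zeta_j$ is at distance at least $e^{d/2-\sigma_j}$ from the other feet, and from the points that lie $i\pi$ above the top foot, or $i\pi$ below the bottom foot, of any block.
\item $\sum_\alpha|q_\alpha|\sigma_\alpha^{-3/2}\le Cd^{-3/2}$.
\end{enumerate}
\end{definition}

Let $\mu$ be the measure with mass $q_j$ at $\zeta_j$, and put
\[
 u_0=\sum_jq_j\big(\log|\zeta-\zeta_j|+\log|\zeta+\overline{\zeta_j}|\big).
\]
Let $E$ be the restriction of $\nabla u_0$ to the strip $|\sigma|\le L^3+2$, with the $L^2$ norm. The charges of each block sum to zero. Therefore
\begin{equation}\label{Ebound}
 \text{the block $\alpha$ contributes at most } CL^{3/2}|q_\alpha|\sigma_\alpha^{-3/2}\text{ to }\|E\|,
\end{equation}
and each derivative with respect to its position gains a factor $\sigma_\alpha^{-1}$. In particular $\|E\|\le CL^{3/2}d^{-3/2}$.

Let $\cA_*$ be obtained from $\cA$ by changing the integrand smoothly, across $L^3\le\sigma\le L^3+1$, into exactly $\frac12|\nabla u|^2$. When $u_0$ is used as a displacement, we cut it off in a fixed compact set so that it vanishes on the core.

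\begin{lemma}\label{axis}
There is a displacement $v$ with $\|v\|\le C\|E\|$ such that $u=u_0+v$ is stationary for $\cA_*$ away from the feet. There is a smooth function $J(E)$, with uniformly bounded derivatives and with $J(0)=0$ and $J'(0)=0$, such that the following holds. If each charge is spread uniformly over a small circle about its foot, then $u$ is a critical point of $\cA_*(u)+2\pi\int u\,d\mu$, with critical value
\[
 \pi\int u_0\,d\mu+2\pi J(E).
\]
\end{lemma}

\begin{proof}
Near the axis, let $u_0^*$ be the harmonic conjugate of $u_0$ that vanishes on $\sigma=0$, so that $\nabla^\perp u_0^*=\nabla u_0$. Let $\chi(\sigma)$ be a fixed cutoff function that vanishes near the axis and the core and is $1$ for large $\sigma$. The field $F=\nabla^\perp(\chi u_0^*)$, continued by $\nabla u_0$, has divergence $2\pi\mu$. So the functional at $u_0+v$ equals $\pi\int u_0\,d\mu$ plus
\[
 \cA_*(u_0+v)-\frac12\int|\nabla u_0|^2-\int F\cdot\nabla v .
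\]
For $\sigma\ge L^3+1$ the combined integrand is $\frac12|\nabla v|^2$. Hence this expression is a smooth function of $(E,v)$ that vanishes to second order at the origin. Its Hessian in $v$ there is $\cQ_0+O(\eps^2)$. The implicit function theorem gives the critical point $v$, and we let $2\pi J$ be the critical value.
\end{proof}

The \emph{reduced area} of the configuration is
\begin{equation}\label{F}
\begin{aligned}
 \cF={}&\sum_jq_jf_*(\zeta_j)+\frac12\sum_{j\ne l}q_jq_l\log|\zeta_j-\zeta_l|
 +\frac12\sum_{j,l}q_jq_l\log|\zeta_j+\overline{\zeta_l}|\\
 &+J(E)-\sum_\alpha\Big(\frac12\sigma_\alpha|q_\alpha|^2+\beta_{\gamma_\alpha}(q_\alpha)\Big).
\end{aligned}
\end{equation}
It does not depend on the angles. Put $f=f_*+u_0+v$ and $f_j=f-q_j\log|\zeta-\zeta_j|$. Lemma~\ref{axis} gives $\dot J=\int v\,d\dot\mu$. So, by \eqref{beta},
\begin{equation}\label{dF}
 \dot\cF=\sum_j\big(f_j(\zeta_j)-q_j\sigma_j-h_j\big)\dot q_j
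 +\sum_j\Big(q_j\nabla f_j(\zeta_j)\cdot\dot\zeta_j-\frac12q_j^2\dot\sigma_j\Big).
\end{equation}

We write $\bp$ for the positions and angles of all the blocks. For a variation of the positions, put
\[
 |\dot\bp|=\max_j|\dot\zeta_j|+\max_{j\ne l}\frac{|\dot\zeta_j-\dot\zeta_l|}{|\zeta_j-\zeta_l|}.
\]

\begin{THEOREM}\label{GLUE}
Let $\mathcal P$ be an open set of symmetric positions and angles. Suppose the growths are given by a smooth function $q$ of the positions, such that the configurations are admissible, $\partial_q\cF$ is negligible, and $|\dot q|\le T|\dot\bp|$. Then there is a smooth function $\cE$ on $\mathcal P$ with the following properties.
\begin{enumerate}[\upshape(1)]
\item $\cE-\cF$ is negligible, and so is its derivative along any variation of the positions with $|\dot\bp|\le1$.
\item Each critical point of $\cE$ gives a complete, properly embedded minimal surface that has one end and contains $X\cup Z$. It is a small perturbation of $H_\iota$ with the blocks and their $\rho_Z$-images inserted at their feet.
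\end{enumerate}
\end{THEOREM}

\section{The proof of theorem~\ref{GLUE}}

\subsection*{The approximate surface}
Put $\rho=\eps^{-2}$ and $z_j=e^{\zeta_j}$. By \eqref{dF}, each block has a height $t_\alpha$ such that
\[
 f_j(\zeta_j)=q_j\sigma_j+h_j+t_\alpha
\]
for all its feet, up to a negligible error. (For a block containing $X$, use that $f$ is odd and take $t_\alpha=0$.) Rotate the block by its angle and translate it to $(z_j,t_\alpha)$.

On the annulus $\rho\le|z-z_j|\le2\rho$, the end of the block and the graph of $f$ differ negligibly, together with their scale-invariant derivatives. Indeed, the end differs from its logarithmic part by $O(\rho^{-1})$, and $f_j$ oscillates by at most $T\rho e^{-d/2}$. Interpolating on these annuli gives a surface $M^0$.

The \emph{core} of a block is the part within distance $C|q_\alpha|$ of its axis, with $C$ large. We give $M^0$ a metric of bounded geometry, in which each such core has unit size and the rest is conformal to $|d\zeta|^2$, with a long cylinder around each foot. Displacements $\phi$ are transversal on the cores and vertical elsewhere. Let $M'$ be the compact part of $M^0$ made of all the cores and of the part over $\{\sigma\le2d^3,\ |\theta|\le11\}$. It has tame area and diameter. We define norms and sources as before, with $M'$ in place of the core.

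The first variation of $M^0$ is a negligible source. It vanishes for $\sigma\le L^3$ and on the blocks inside radius $\rho$. Elsewhere it comes from the interpolation, or from the difference between $\cA$ and $\cA_*$. That difference carries the square of the slope as a factor, and the slope there is negligible.

\subsection*{The linear problem}
On the core of each block, choose linear functionals $\lambda_i$, given by smooth densities, that vanish on the vertical translation field and are dual to the following Jacobi fields: the two horizontal translations and, for a three-ended block, the rotation. For a block containing $X$ we use only translation along $X$, which gives its only symmetric bounded Jacobi field. The $\lambda_i$ move with the block and depend smoothly on $q_\alpha$. Let $\cH$ be the space of symmetric displacements annihilated by all the $\lambda_i$, and let $\cQ$ be the second variation of $M^0$.

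\begin{lemma}\label{linear}
For every source $\mathsf f$ there are unique $\phi\in\cH$ and $c_i\in\RR$ with $\cQ(\phi,\cdot)=\mathsf f+\sum c_i\lambda_i$. Moreover $\|\phi\|+\sum|c_i|\le T\|\mathsf f\|$.
\end{lemma}

\begin{proof}
On a complete block, use the scale-invariant norm given by the Dirichlet integral and by the $L^2$ norm on the rescaled core. The second variation $\cQ_\alpha$ is a compact perturbation of a coercive form, and its kernel consists of the bounded Jacobi fields. After we impose $\lambda_i=0$, only vertical translation remains in the kernel.

Compactly supported displacements are dense, since the ends are parabolic. So, enlarging the cores if necessary, we can choose a maximal negative subspace supported in the core. On its $\cQ_\alpha$-orthogonal complement, $\cQ_\alpha(\phi)\ge c[\phi]_\alpha^2$, where $[\phi]_\alpha$ is the distance to the vertical translations. Do the same for the form $\cQ_0$ on $H_\iota$, which has no kernel.

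Let $\cH_-\subset\cH$ be the sum of the negative subspaces, and let $\cH_+\subset\cH$ be defined by all these orthogonality conditions. Then $\cH=\cH_+\oplus\cH_-$, and $\cQ\le-T^{-1}\|\cdot\|_1^2$ on $\cH_-$.

Let $\phi\in\cH_+$. Each cylinder $\rho^{1/2}\le|z-z_j|\le\rho$ has length $L^3$. So it contains a unit segment that carries at most a fraction $2L^{-3}$ of the Dirichlet integral of $\phi$ on the cylinder. Interpolate between $\phi$ and its mean value across each such segment, in both directions. This produces displacements $\phi_\alpha$ of the complete blocks, constant beyond the segments, and a displacement $\phi_0$ of $H_\iota$, constant inside them. Put $S=\|\phi_0\|_1^2+\sum[\phi_\alpha]_\alpha^2$. Then
\[
 \cQ(\phi)=\cQ_0(\phi_0)+\sum_\alpha\cQ_\alpha(\phi_\alpha)+o(1)S\ge cS.
\]
Since $M'$ has bounded geometry and tame size, the Poincar\'e inequality gives $\|\phi\|_1^2\le TS$. Thus $\cQ\ge T^{-1}\|\cdot\|_1^2$ on $\cH_+$.

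Testing $\phi_++\phi_-$ against $\phi_+-\phi_-$ shows that $\cQ$ is invertible on $\cH$, with tame inverse for $\|\cdot\|_1$. Testing against functions supported in the cores bounds the $c_i$. The Schauder estimates give the rest.
\end{proof}

\subsection*{The function $\cE$}
On a ball of radius $1/T$, the first variation is a smooth map from displacements to sources, with tame second derivative. By lemma~\ref{linear} and the contraction principle, there is a negligible $\phi\in\cH$ such that the displaced surface $M_\bp$ has first variation $\sum c_i\lambda_i$, with negligible $c_i$. It depends smoothly on $\bp$ by the implicit function theorem.

Let $2\pi\cE(\bp)$ be the excess of the area of $M_\bp$ over that of $H_\iota$, with the divergence term at infinity removed as in the definition of $\cA$. Then $2\pi\dot\cE$ is $\sum c_i\lambda_i$ applied to the transversal velocity of $M_\bp$. The term $\dot\phi$ in that velocity causes no difficulty, because $\lambda_i(\dot\phi)=-\dot\lambda_i(\phi)$.

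Translate one block and its mirror image horizontally with unit speed in $\RR^3$. Then $|\dot\bp|\le Ce^{-d/2}$, so $\dot q$ and the $\dot t_\alpha$ are negligible. Rotating a block does not change $q$ or $t_\alpha$ at all. So the matrix of values of the $\lambda_i$ on these variations is negligibly different from the identity. Hence at a critical point of $\cE$ all the $c_i$ vanish, and $M_\bp$ is minimal.

\subsection*{Proof of (1)}
In this subsection equalities hold up to negligible errors. We may replace $M_\bp$ by $M^0$ in computing $\cE$. Spread each charge over the circle $|z-z_j|=\rho$. Inside that circle, $u=u_0+v$ then equals the constant $q_j\log\rho+h_j+t_\alpha-f_*(\zeta_j)$. Let $\mathcal G$ be the sum of $J$ and the two double sums in \eqref{F}. By lemma~\ref{axis}, the part of the surface outside the circles contributes
\[
 \frac{\cA_*(u)}{2\pi}=\mathcal G+\frac12\sum q_j^2(\log\rho-\sigma_j)-\sum q_j\big(q_j\log\rho+h_j-f_*(\zeta_j)\big)
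\]
to $\cE$. By \eqref{blockarea}, the blocks contribute $\frac12\sum q_j(q_j\log\rho+h_j)-\frac14\sum q_j^2$. The sum of the two is $\cF$.

Now vary the positions with $|\dot\bp|\le1$. Choose a symmetric horizontal vector field $Y$ on the sheets that is supported near the feet, equals $\dot z_j$ on $|z-z_j|\le4\rho$, and has tame Lipschitz constant. The definition of $|\dot\bp|$ makes this possible. On the cores of the blocks, the velocity of $M_\bp$ differs from $Y$ by a tame amount, apart from $\dot\phi$. So $2\pi\dot\cE$ is the first variation of $M_\bp$ along $Y$.

The field $Y$ moves the blocks rigidly. On the rest of its support the slope is negligible, and the Dirichlet integral of $f$ is tame. Expanding the area integrand and discarding $\phi$ gives
\[
 2\pi\dot\cE=\int\Big(\frac12|\nabla f|^2\operatorname{div}Y-\langle\nabla f,\nabla_{\nabla f}Y\rangle\Big),
\]
with derivatives taken in $z$. Since $f$ is harmonic up to a negligible error, this is a sum of residues at the feet:
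\[
 \dot\cE=\sum_jq_j\,\nabla\big(f-q_j\log|z-z_j|\big)(z_j)\cdot\dot z_j .
\]
Finally,
\[
 \log|z-z_j|=\log|\zeta-\zeta_j|+\sigma_j+\tfrac12\Re(\zeta-\zeta_j)+O(|\zeta-\zeta_j|^2).
\]
So $\dot\cE$ equals the second sum in \eqref{dF}. The first sum is negligible by hypothesis.

\subsection*{Proof of (2)}
It remains to show that the minimal surface $M_\bp$ is embedded. Let $\tilde f$ be its height function. For $\sigma\le d/2$, the displacement from $H_\iota$ is $o(1)$ on the core and has gradient $o(1)$ everywhere, so this part is embedded.

For $\sigma\ge d/2$, consider $D(\zeta)=\tilde f(\zeta+i\pi)-\tilde f(\zeta)$ on the set where neither $\zeta$ nor $\zeta+i\pi$ lies in a disk $|z-z_j|<\rho$. As a difference of two minimal graphs, $D$ obeys the maximum principle. It is close to $\pi$ on $\sigma=d/2$ and at infinity. By condition~(b) of definition~\ref{admissible}, there are two kinds of boundary circles.
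\begin{enumerate}[$\bullet$]
\item Both sheets are ends of one block. Then $D\ge c|q_\alpha|\log\rho$ on the circle.
\item One sheet is the top or the bottom end of a block, and the other has no foot nearby. Top ends have positive growth and bottom ends have negative growth, so $D$ decreases as we move away from the circle. Thus $D$ has no minimum there.
\end{enumerate}
Hence $D\ge1/T$ everywhere. Each truncated block is embedded, and it lies between the heights of its top and bottom boundary curves. The sheets just above and just below it oscillate negligibly over its disk, so they do not meet it. Thus $M_\bp$ is embedded. Outside a compact set it is the graph of a function $\tilde f$ with $\nabla(\tilde f-\theta)\to0$, so it is proper and has one end. \qed

\section*{\bf Part II: Balanced configurations}

\section{The setup}

\subsection*{The forces}
This paragraph is only motivation. The term $-\frac12\sigma_\alpha|q_\alpha|^2$ in \eqref{F} acts like a weight: $\cF$ increases when a block moves toward the axis. The image charges act in the opposite direction, but they are weak. A \emph{belt} of $k$ necks of size about $1/k$ around the axis has weight about $1/k$. Its image at distance $2s$ gives it a lift of about $s^{-3}$, so it can be in equilibrium. Belts also push one another, and a column of belts can carry one more object, the \emph{crown}, very far from the axis. The crown is a tiny ring of Costa--Hoffman--Meeks surfaces. It carries almost all of the genus, and their genera can be prescribed almost freely.

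\subsection*{The configurations}
Let $k=\lfloor d^{3.9}\rfloor$. Choose an integer $N\in[d^{0.8},d^{0.8}+2]$ with $2N\equiv g-\iota\pmod4$, and define the integer $n=g/4-o(g)$ by
\begin{equation}\label{genus}
 g=\iota+N(4k+6)+4+4n .
\end{equation}
A \emph{word} is a sequence $\bw=(\gamma_1,\dots,\gamma_m)$ with $1\le\gamma_j\le37$ and $\sum(\gamma_j+2)=n$. Thus $m$ is comparable to $d^5$. To each word we associate configurations made of $N$ belts and one crown. We call these the \emph{units} and number them $1,\dots,N+1$. We omit the number of the unit from the notation when possible.

A \emph{belt} at distance $s$ has angles $0=x_0<x_1<\dots<x_k<\pi/2$ and offsets $\delta_0,\dots,\delta_k$ with sum zero. It consists of
\begin{enumerate}[$\bullet$]
\item for $1\le j\le k$, a catenoid $\cN_0(-a_j,a_j)$ with top foot $s+\delta_j+ix_j$, and its mirror image;
\item a Costa surface $\cN_1(-a_0,0,a_0)$ with middle foot $s+\delta_0$.
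\end{enumerate}
Put $w_0=2$ and $w_j=1$ for $j\ge1$. Let $\hat a_j=a_j/w_j$, $P=\sum a_j$, and $\bar a=P/(k+2)$.

The \emph{crown} at distance $s$ has angles $0<x_1<\dots<x_m<\pi/2$, offsets $\delta_1,\dots,\delta_m$ with sum zero, and two more parameters $\tau$ and $y$. We say that the point $s+e^{-\tau}\xi+i\pi l$ has \emph{position} $\xi$ and \emph{level} $l$. The crown consists of the following blocks and their mirror images:
\begin{enumerate}[$\bullet$]
\item for $1\le j\le m$, a \emph{ring block} of genus $\gamma_j$ at position $\xi_j=e^{\delta_j+2ix_j}$ and levels $-1,0,1$, with growths $b_j(-1,0,1)+e_j(1,-2,1)$;
\item a catenoid $\cN_0(-b_0,b_0)$ at position $iy$ and levels $1,2$.
\end{enumerate}
We write $\sum'$ for a sum over all $2m$ ring blocks. Put $Q=\sum'b_j$ and $\bar b=Q/2m$.

Inserting a block of genus $\gamma$ with $r$ ends adds $\gamma+r-1$ to the genus, and every block appears twice in $\RR^3$. By \eqref{genus}, the resulting surfaces have genus $g$.

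Until section~\ref{saddle} we take $y=0$ and $e_j=0$. The other variables form three groups.
\begin{enumerate}[\upshape(i)]
\item $\bx$ consists of all the $x_j$ and of the distances $s_1,\dots,s_{N+1}$. With $s_0=0$ and $\ell_i=s_i-s_{i-1}$, we require
\[
 d\le\ell_i\le d^{3/2}\quad(i\le N),\qquad d^{0.55}\le\ell_{N+1}\le d^{3/2}.
\]
Thus the distance $s_c=s_{N+1}$ of the crown satisfies $d^{1.8}\le s_c\le Cd^{2.3}$.
\item $q$ consists of the sizes. In each belt we require $c_0\le P\le2\pi$ and $|\hat a_j/\bar a-1|\le\frac1{10}$. The constant $c_0$ is fixed in the proof of proposition~\ref{estimates}. In the crown we require
\[
 2\pi\le s_cQ\le4\pi,\qquad 0\le Q-2b_0\le2\bar b,\qquad |b_j/\bar b-1|\le\tfrac1{10}\quad(j\ge1).
\]
\item $\by$ consists of the offsets and of $\tau/s_c\in[\frac12,\frac34]$. In each unit we require
\[
 \|\delta\|^2:=\sum_{j<l}\frac{(\delta_j-\delta_l)^2}{(x_j-x_l)^2}\le\epsilon_1^2,
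\]
where $\epsilon_1$ is a small constant.
\end{enumerate}
For fixed $\bx$, the domains of $q$ and of $\by$ are compact and convex. When $s_c$ varies, we keep the $s_cb_j$ and $\tau/s_c$ fixed. Since the offsets sum to zero,
\begin{equation}\label{poincare}
 \sum\delta_j^2\le Ck^{-1}\|\delta\|^2\ \text{ in a belt},\qquad
 \sum\delta_j^2\le Cm^{-1}\|\delta\|^2\ \text{ in the crown}.
\end{equation}
We call $\bx$ \emph{separated} if in each unit $x_1$, the differences $x_{j+1}-x_j$, and the distance from the last angle to $\pi/2$ are all at least $1/T$. Separated configurations are admissible.

\subsection*{The reduced area of these configurations}
In \eqref{F}, replace each foot of the crown by $s_c+i\pi l$, except in the logarithms of distances between two feet of the crown on the same level. Call the result $\cF^\circ$. On separated configurations, $\cF-\cF^\circ$ and its derivatives are $O(Te^{-\tau})$, hence negligible. Write
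\[
 \cF^\circ=\cF_1+\dots+\cF_{N+1}+\cR .
\]
Here $\cF_i$ contains $\sum q_j\theta_j$, the first double sum, and the last sum of \eqref{F}, all restricted to unit $i$.

Two unit necks whose angles differ by $t$ have interaction $K(t)=\log\frac{t^2}{\pi^2-t^2}$. Put
\[
 \Gamma(x,x')=K(x-x')+K(\pi-x-x').
\]
The Costa surface has the same charges as two necks with top feet at $\theta=0$ and $\theta=\pi$. So for a belt with $\delta=0$,
\begin{equation}\label{belt}
\begin{aligned}
 \cF_i={}&2\pi P+2\sum_{0\le j<l}a_ja_l\Gamma(x_j,x_l)+\sum_{j\ge1}a_j^2K(\pi-2x_j)\\
 &-2\sum_{j\ge0}w_j\hat a_j^2\big(s_i-\log\hat a_j+C_j\big),
\end{aligned}
\end{equation}
where $C_j$ depends only on the type of the block. Note that
\begin{equation}\label{Gamma}
 \Gamma(x,x')=2\log|x-x'|-\log(x+x')+2\log(\pi-x-x')+\text{a Lipschitz function}.
\end{equation}
For the crown,
\begin{equation}\label{crown}
\begin{aligned}
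 \cF_{N+1}={}&2\pi(b_0+Q)-2s_cb_0^2-\tau Q(Q-2b_0)-(s_c-\tau)\sum{}'b_j^2+\mathcal U\\
 &+\sum{}'b_j(Q-2b_0-b_j)\delta_j-\sum{}'\beta_{\gamma_j}(-b_j,0,b_j)+\mathcal C(b_0,Q).
\end{aligned}
\end{equation}
Here $\mathcal C=O(LQ^2)$, with first derivatives $O(LQ)$, collects the interactions between different levels and the terms $\beta_0$. Also
\[
 \mathcal U=\frac12\sum_{j\ne l}{}'\,b_jb_l\log\Big(4\sinh^2\frac{\delta_j-\delta_l}2+4\sin^2(x_j-x_l)\Big),
\]
where mirror blocks have angle $-x_j$.

Unit $i$ has dipole moment $p_i=\sum q_j\theta_j$. This is $2\pi P$ for a belt, and $2\pi(b_0+Q)\asymp1/s_c$ for the crown. Put
\[
 \cR_0=-\sum_{0\le i<i'}\frac{p_ip_{i'}}{(s_{i'}-s_i)^2}-\frac12\sum_{i,i'\ge1}\frac{p_ip_{i'}}{(s_i+s_{i'})^2},
 \qquad F_i=\frac{\partial\cR_0}{\partial s_i},
\]
where the $p_i$ are held fixed in the derivative.

Each unit is a positive combination of \emph{elementary dipoles}, with charges $\pm1$ at $\zeta\pm i\pi/2$. Let $\varphi_i(\zeta)$ be the derivative of $\cR$ with respect to the weight of the elementary dipole at a point $\zeta$ with $|\zeta-s_i|\le5$.

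\begin{lemma}\label{far}
The function $\cR$ depends on the crown only through $s_c$, $b_0$ and $Q$. Moreover:
\begin{enumerate}[\upshape(1)]
\item $\varphi_i=O(d^{-1})$ for all $i$. For a belt, $\nabla\varphi_i=(F_i/2P,0)+O(L^3d^{-4})$.
\item At fixed charges, $\partial\cR/\partial s_i$ is obtained from $F_i$ by multiplying each term by $1+o(1)$ and adding $O(L^3d^{-3/2}p_is_i^{-5/2})$.
\item The Hessian of $\cR$ in the offsets is bounded by $CL^3d^{-4}k^{-1}\sum\dot\delta_j^2$, where the sum is over all the belts.
\end{enumerate}
\end{lemma}

\begin{proof}
Two elementary dipoles at horizontal distance $\ell$, with bounded vertical offset, have interaction $-\pi^2\ell^{-2}+O(\ell^{-3})$, and each derivative gains a factor $\ell^{-1}$. By lemma~\ref{base}(1), the term $\sum q_ju_*(\zeta_j)$ has the same form, with the base acting as a unit at $s_0=0$. By \eqref{Ebound}, the $r$th derivative of the contribution of $J$ to $\varphi_i$ is $O(L^3d^{-3/2}s_i^{-3/2-r})$. This gives (2) and the first bound in (1).

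The belts are at least $d$ apart, and $p_{N+1}\ell_{N+1}^{-4}\le Cd^{-4}$. So $\nabla^2\varphi_i=O(L^3d^{-4})$ for $i\le N$. Since $\varphi_i$ is even in $\theta$, (1) follows.

For (3), put $t_i=\sum a_j|\dot\delta_j|$, summed over belt $i$, so that $t_i^2\le Ck^{-1}\sum\dot\delta_j^2$. The diagonal terms are controlled by $\nabla^2\varphi_i$. The others are at most a constant times
\[
 \sum_{i\ne i'}\frac{t_it_{i'}}{|s_i-s_{i'}|^4}+\sum_i\frac{t_i^2}{s_i^4}+L^3\Big(\sum_i t_is_i^{-5/2}\Big)^2\le CL^3d^{-4}\sum_it_i^2 .\qedhere
\]
\end{proof}

\section{Convexity and concavity}

\begin{lemma}\label{convex}
If $\epsilon_1$ is small, then the following hold.
\begin{enumerate}[\upshape(1)]
\item The Hessian of $\cF^\circ$ in the offsets is comparable to the sum of $\bar a^2\|\dot\delta\|^2$ over the belts, plus $\bar b^2\|\dot\delta\|^2$ for the crown. Also $\cF^\circ$ is linear in $\tau$, with a coefficient independent of the offsets.
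\item If $\bx$ is separated, then $\partial_q^2\cF^\circ\le-\frac d4|\dot q|^2$. This remains true if the $e_j$ are included among the variables.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Consider two indices $j<l$ in a belt. Put $w=x_l-x_j$ and $p=x_l+x_j$, so that $w\le p\le\pi-w$. Two feet at vertical distance $\Delta$ contribute the product of their charges times $\frac12\log(\Delta^2+(\delta_j-\delta_l)^2)$. All the distances $\Delta$ that occur are at least $w$. So the second derivative of this logarithm is $\Delta^{-2}(1+O(\epsilon_1^2))$. The signed sum of the $\Delta^{-2}$ is
\[
 \frac2{w^2}-\frac1{(\pi-w)^2}-\frac1{(\pi+w)^2}+\frac2{(\pi-p)^2}-\frac1{p^2}-\frac1{(2\pi-p)^2}
 \ \ge\ \frac1{w^2}-\frac1{\pi^2}\ \ge\ \frac3{4w^2}.
\]
Thus the Hessian of $\cF_i$ is comparable to $\bar a^2\|\dot\delta\|^2$. By \eqref{poincare} and lemma~\ref{far}(3), the Hessian of $\cR$ is much smaller. For the crown, the assertions follow directly from \eqref{crown}.

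(2) It suffices to treat $\cF$. Spread each $\dot q_j$ over the circle of radius $r_j=\frac13e^{d/2-\sigma_j}$ about its foot. These circles are disjoint, and the Dirichlet integral of the resulting potential is nonnegative. So the Hessian of the two double sums in \eqref{F} is at most $-\sum\dot q_j^2\log r_j$. By \eqref{beta}, the Hessian of $\beta$ is $O(L)$. By \eqref{Ebound} and the Cauchy--Schwarz inequality, the Hessian of $J$ is at most
\[
 CL^3\sum_\alpha\sigma_\alpha^{-3}\,|\dot q|^2\le CL^3(kd^{-3}+ms_c^{-3})|\dot q|^2=o(d)|\dot q|^2 .
\]
Since $\sigma_j+\log r_j=d/2-\log3$, the assertion follows.
\end{proof}

At $\delta=0$, the derivatives of $\cF^\circ$ with respect to the offsets of a unit are
\begin{equation}\label{gradient}
 -2w_j\hat a_j^2+2a_j\,\partial_\sigma\varphi_i\ \text{ in belt $i$},\qquad 2b_j(Q-2b_0-b_j)\ \text{ in the crown}.
\end{equation}
Combining this with \eqref{poincare} and lemma~\ref{convex}(1) gives:

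\begin{lemma}\label{straight}
Setting the offsets of the crown to zero changes $\cF^\circ$ by $O(\bar b^2)$. If $|F_i|\le C/k$, then setting the offsets of belt $i$ to zero changes $\cF^\circ$ by $O(\bar a^2)$.
\end{lemma}

\section{Almost maximal configurations}

Define
\[
 \Psi(\bx,q)=\min_\by\cF^\circ,\qquad W(\bw)=\sup_{\bx,q}\Psi,\qquad \eta=d^{-15}.
\]
We say that $(\bx,q)$ is \emph{almost maximal} if $\Psi(\bx,q)\ge W(\bw)-\eta$. Note that $\eta$ is much smaller than $\bar a^2$ and $\bar b^2$, since
\begin{equation}\label{bbar}
 cd^{-14.6}\le\bar b^2\le Cd^{-13.6}.
\end{equation}

The supremum is finite. Indeed, $\Gamma(x,x')$ decreases as $x+x'$ increases with $w=|x-x'|$ fixed, so
\[
 \Gamma(x,x')\le\log\frac{w(\pi-w)}{(\pi+w)(2\pi-w)}\le-\log9 .
\]
Also $2a_0\Gamma(0,x_j)+a_jK(\pi-2x_j)\le C\bar a$, because $2a_0>a_j$. This is the purpose of the Costa surface: it keeps the two ends of the belt from collapsing onto each other. Since $s_i/k\to0$, we get, for $\delta=0$,
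\begin{equation}\label{upper}
 \cF_i\le2\pi P-2P^2+o(1)\qquad(i\le N).
\end{equation}
The other terms of $\cF^\circ$ are clearly bounded above.

We will need to move ring blocks past each other, and this changes the word. Call two words \emph{neighbors} if one is obtained from the other by moving a single letter. Call $\bw$ \emph{good} if
\[
 W(\bw')\le W(\bw)+L^2d^{-13.6}\quad\text{for every neighbor $\bw'$ of $\bw$.}
\]

\begin{lemma}\label{good}
There are at least $1.465^n\,e^{-o(g)}$ good words.
\end{lemma}

\begin{proof}
Since $\sum_{j=3}^{39}1.465^{-j}>1$, induction on $n$ shows that there are at least $c\cdot1.465^n$ words. For two words of the same length $m$, the functions $\cF^\circ$ differ only in the terms $\beta_{\gamma_j}$. By \eqref{beta} and \eqref{bbar}, the two values of $W$ differ by at most $Cmd^{-13.6}$.

A word that is not good has a neighbor for which $W$ is larger by more than $L^2d^{-13.6}$. So from any word we reach a good one in at most $Cm/L^2$ steps. A word has at most $m^2$ neighbors. Hence a good word is reached from at most $(m^2+1)^{Cm/L^2}=e^{o(g)}$ words.
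\end{proof}

\begin{proposition}\label{estimates}
Let $\bw$ be good and let $(\bx,q)$ be almost maximal. Then:
\begin{enumerate}[\upshape(1)]
\item $\bx$ is separated.
\item Each $\ell_i$ is at distance more than $1$ from the ends of its interval, and $|F_i|\le C/k$ for $i\le N$.
\item $\hat a_j=(1+o(1))\bar a$ in each belt, and $b_j=(1+o(1))\bar b$ for $j\ge1$.
\item $2c_0\le P\le\pi+o(1)$ in each belt, and $s_cQ=3\pi+o(1)$.
\item $\big|\sum'b_je^{4ix_j}\big|\le CQ\sqrt{L/m}$.
\end{enumerate}
\end{proposition}

\begin{proof}
No change of $(\bx,q)$ can raise $\cF^\circ$ by more than $\eta$ for every value of $\by$. For changes inside one unit, lemma~\ref{straight} allows us to set the offsets of that unit to zero, at the cost of replacing $\eta$ by $C\bar a^2$ or $C\bar b^2$. For belts this requires (2). We therefore argue in the following order.

\smallskip
\emph{Step 1: separation in the crown.}
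With zero offsets, $\mathcal U$ is a sum of terms $\log(x_l-x_j)$, $\log(x_l+x_j)$ and $\log(\pi-x_l-x_j)$, with positive coefficients comparable to $\bar b^2$, and of Lipschitz terms. The last two kinds also occur with $j=l$.

Multiply $x_1,\dots,x_j$ by $1-m^{-2}$. Each of the $O(m^2)$ terms decreases by at most $C\bar b^2m^{-2}$, while the gap $x_{j+1}-x_j$ grows by $m^{-2}x_j$. (For $j=m$, put $x_{m+1}=\pi/2$.) The total gain is at most $C\bar b^2$, so $x_{j+1}-x_j\ge cm^{-2}x_j$.

Now suppose $t=x_1\le m^{-4}$. Apply to all the angles the map
\begin{equation}\label{stretch}
 x\longmapsto\frac{\pi/2}{\pi/2+(m-1)t}\,\big(x+(m-1)\min(x,t)\big).
\end{equation}
The total loss is again $O(\bar b^2)$, and the term $\log2x_1$ gains $c\bar b^2\log m$. This is impossible, so $x_1>m^{-4}$.

It follows that $\mathcal U=O(L^2Q^2)$. So \eqref{crown} becomes
\begin{equation}\label{crown2}
 \cF_{N+1}=s_c^{-1}\Big(3\pi\hat Q-\frac12\hat Q^2+o(1)\Big),\qquad \hat Q=s_cQ\in[2\pi,4\pi].
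\end{equation}
The bracket is bounded below by a positive constant, and $\partial\cF_{N+1}/\partial s_c\asymp-s_c^{-2}$.

\smallskip
\emph{Step 2: proof of (2).}
Increase $\ell_i$ alone, so that the units $i,\dots,N+1$ move outward. By lemma~\ref{far}, the derivative of $\cF^\circ$ consists of
\begin{enumerate}[$\bullet$]
\item positive terms, one for each pair made of a moving unit and either a fixed unit or an image, comparable to the product of the two moments divided by the cube of the distance;
\item a negative term comparable to $1/k$ for each moving belt, and a negative term comparable to $s_c^{-2}$ for the crown.
\end{enumerate}
The contribution of $J$, and that of the factor $1/s_c$ in the sizes of the crown, are absorbed in the negative terms. The negative terms total at most $C(N/k+s_c^{-2})\le Cd^{-3.1}$.

If $i\le N$ and $\ell_i\le2d$, then one positive term is at least $cd^{-3}$. (For $i=1$, use the image of the first belt.) If $i=N+1$ and $\ell_i\le2d^{0.55}$, then one positive term is at least $cs_c^{-1}d^{-1.65}\gg s_c^{-2}$. If $\ell_i\ge\frac12d^{3/2}$, then the positive terms for a moving unit $i'$ total at most
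\[
 Cp_{i'}\sum_{r\ge0}(d^{3/2}+rd)^{-3}\le Cp_{i'}d^{-4},
\]
which is much less than its negative term. In each case, moving $\ell_i$ by $1$ away from the end of its interval gains much more than $\eta$. This proves the first assertion of (2).

Moving a single belt by $\pm1$ changes $\cF^\circ$ by $\pm F_i+O(1/k)$, for every $\by$. This proves the second assertion. By lemma~\ref{far}(1), we now have $|\nabla\varphi_i|\le C/k$. This bound, like $F_i$ itself, is unaffected by changes inside the belt that preserve $P$.

\smallskip
\emph{Step 3: separation in a belt.}
We use \eqref{belt} and \eqref{Gamma}, and the two moves of step 1 with $k$ in place of $m$. They change $\cR$ by $O(\bar a^2)$. The first move does not decrease the terms $-\log(x_j+x_l)$. So it gives $x_{j+1}-x_j\ge ck^{-2}x_j$ as before.

Let $\nu(t)$ be the number of $j\ge1$ with $x_j\le t$. Suppose that $\nu(t)\ge1$ and $t\le k^{-4}$, and apply \eqref{stretch}. Each pair of angles in $[0,t]$ gains $2a_ja_l\log k$. The term $a_j^2K(\pi-2x_j)$ loses $a_j^2\log k$, which is less than half the gain of the pair $(0,j)$. So these angles gain at least $c\,\nu(t)^2\bar a^2\log k$ in all.

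For the other pairs, only the terms $-\log(x_j+x_l)$ can lose more than $C\bar a^2k^{-2}$. This happens only when the larger angle lies in $(t,k^3t]$, and the loss is then at most $C\bar a^2\log k$. The total loss is therefore at most
\[
 C\big(\nu(k^3t)-\nu(t)\big)\,\nu(k^3t)\,\bar a^2\log k+C\bar a^2 .
\]
Almost maximality forces $\nu(k^3t)\ge(1+c)\nu(t)$. Starting from $t=x_1$, this can happen at most $C\log k$ times. Hence $x_1\ge k^{-C\log k}$, which completes the proof of (1).

\smallskip
\emph{Step 4: proof of (3).}
In a belt, put $V_j=\sum_{l\ne j}a_l\Gamma(x_l,x_j)$. By (1), each term of this sum is $O(\bar aL^2)$. Let $h\ge1/T$ be the smallest separation divided by $k$. For $j\ge1$ and $l\ne j$, move neck $j$ to the angle $x_l+h$. This changes $\cF^\circ$ by $2a_j(V_l-V_j)+O(\bar a^2L^2)$. Therefore
\[
 V_l\le V_j+C\bar aL^2\qquad(j\ge1,\ l\ge0).
\]
Also $\Gamma(x_l,x)$ decreases for $x\in[0,x_l)$, so $V_0\ge V_1-C\bar aL^2$. Thus all the $V_j$ agree up to $O(\bar aL^2)$.

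Now replace $\hat a_j$ and $\hat a_l$ by their mean with weights $w_j$ and $w_l$. This preserves $P$ and the constraints. By \eqref{belt}, it gains at least $cs_i(\hat a_j-\hat a_l)^2-C\bar a^2L^2$. So $|\hat a_j-\hat a_l|\le C\bar aLd^{-1/2}$.

In the crown we make the same two moves. Placing one ring block next to another gives a configuration for the same word or for a neighbor. Since $\bw$ is good, \eqref{bbar} shows that the gain is at most $CL^2d\,\bar b^2$. So the potentials
\[
 \sum_{l\ne j}b_l\log\big|4\sin(x_l-x_j)\sin(x_l+x_j)\big|
\]
agree up to $O(L^2d\,\bar b)$. Averaging $b_j$ and $b_l$ then gains at least
\[
 c(s_c-\tau)(b_j-b_l)^2-CL^2d\,\bar b^2 .
\]
Since $s_c-\tau\ge\frac14d^{1.8}$, we get $|b_j-b_l|\le C\bar bLd^{-0.4}$.

\smallskip
\emph{Step 5: proof of (4) and (5).}
A belt with equally spaced angles and equal $\hat a_j$ has $\cF_i\ge2\pi P-C_1P^2-o(1)$, for an absolute constant $C_1\ge1$. For $P=1/C_1$, this is at least $5/C_1$. Exchanging one belt for another changes $\cR$ by $o(1)$, and the offsets affect $\cF^\circ$ by $o(1)$. With $c_0=1/(10C_1)$, the bounds on $P$ follow from \eqref{upper}.

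Rescaling the sizes of the crown changes $\cR$ by $o(1/s_c)$. So \eqref{crown2} gives $\hat Q=3\pi+o(1)$.

Finally, replace the ring by a regular $2m$-gon with equal sizes. For that ring $\mathcal U\ge0$, the sum $\sum'b_j^2$ is no larger, and the terms $\beta$ change by $O(LQ^2/m)$. So the original ring, with zero offsets, has $\mathcal U\ge-CLQ^2/m$. On the other hand, put $r=1-1/m$. Since $|re^{i\phi}-1|^2\ge r|e^{i\phi}-1|^2$, expanding the logarithm gives
\[
 \mathcal U\le-\sum_{l\ge1}\frac{r^l}l\Big|\sum{}'b_je^{2ilx_j}\Big|^2+CLQ^2/m .
\]
The term $l=2$ gives (5).
\end{proof}

\section{The saddle point}\label{saddle}

Fix a good word. Put $\Phi(\bx)=\max_q\Psi(\bx,q)$ and $\mathcal K=\{\Phi\ge W(\bw)-\eta\}$. The function $\Phi$ is continuous. By proposition~\ref{estimates}, $\mathcal K$ is a compact subset of the interior of the domain of $\bx$. From now on we include the $e_j$ in $q$, and $y$ in $\by$.

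\begin{proposition}\label{nondegenerate}
For each $\bx\in\mathcal K$ there is a critical point $(q^*,\by^*)$ of $\cF^\circ(\bx,\cdot,\cdot)$ with critical value $\Phi(\bx)$. It depends smoothly on $\bx$ in the interior of $\mathcal K$.

For $\by$ within distance $1/T$ of $\by^*$, the equation $\partial_q\cF^\circ=0$ has a unique solution $q(\bx,\by)$ near $q^*$. This solution has tame derivatives. The function $\hat\cF(\bx,\by)=\cF^\circ(\bx,q(\bx,\by),\by)$ has tame derivatives up to third order, and $\partial_\by^2\hat\cF\ge1/T$ at $\by^*$.
\end{proposition}

\begin{proof}
First keep $y=0$ and $e_j=0$. By lemma~\ref{convex} and the minimax theorem, there is a saddle point $(q^*,\by^*)$ with value $\Phi(\bx)$. The pair $(\bx,q^*)$ is almost maximal. We claim that the saddle point lies in the interior of all the constraints.

For the constraints on $P$, $s_cQ$, $\hat a_j$ and $b_j$, this follows from proposition~\ref{estimates}(3) and (4). Next consider the derivatives \eqref{gradient}. In the crown they agree with each other up to $o(\bar b^2)$. In a belt, by lemma~\ref{far}(1), those with $j\ge1$ agree up to $o(\bar a^2)$, and the remaining one is $O(\bar a^2)$. The offsets sum to zero. So by \eqref{poincare}, the derivative in the direction $\dot\delta$ is $o(\bar b^2)\|\dot\delta\|$ in the crown and $o(\bar a^2)\|\dot\delta\|$ in a belt. Lemma~\ref{convex}(1) now gives $\|\delta^*\|=o(1)$ in every unit.

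It remains to consider $\tau$ and $b_0$. From \eqref{crown},
\[
 \partial_{b_0}\cF^\circ=2\pi(3\tau/s_c-2)+o(1),\qquad
 \partial_\tau\cF^\circ=Q\big((1+o(1))\bar b-(Q-2b_0)\big).
\]
If $\tau/s_c=\frac34$, then $b_0$ is as large as possible, so $Q-2b_0=0$ and $\partial_\tau\cF^\circ>0$. This contradicts minimality in $\tau$. If $\tau/s_c=\frac12$, then $Q-2b_0=2\bar b$ and $\partial_\tau\cF^\circ<0$, again a contradiction. So $\partial_\tau\cF^\circ=0$, and $Q-2b_0=(1+o(1))\bar b$. This proves the claim.

The saddle point is unique. Indeed, strict concavity determines $q^*$, strict convexity then determines $\delta^*$, and the equation $\partial_{b_0}\cF^\circ=0$ determines $\tau^*$.

Now let $y$ and the $e_j$ vary. The mirror image of a ring block has the opposite value of $e_j$, so the total charge on each level does not change. The only terms of $\cF^\circ$ that involve $y$ are
\[
 -b_0\sum{}'\big((b_j+e_j)\log|\xi_j-iy|+(b_j-e_j)\log|\xi_j+iy|\big).
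\]
The remaining terms are even in $e=(e_j)$. So $\cF^\circ$ is invariant under $(y,e)\mapsto(-y,-e)$, and our point is critical in these variables too.

The derivatives of $\cF^\circ$ of any fixed order are tame. By lemma~\ref{convex}(2), the implicit function theorem gives $q(\bx,\by)$ with the stated bounds. Moreover,
\begin{equation}\label{schur}
 \partial_\by^2\hat\cF(\dot\by,\dot\by)\ \ge\ \partial_\by^2\cF^\circ(\dot\by,\dot\by)
 +\frac{\big(\partial_\by\partial_q\cF^\circ(\dot\by,\dot q)\big)^2}{|\partial_q^2\cF^\circ(\dot q,\dot q)|}
 \qquad\text{for every }\dot q\ne0 .
\end{equation}
By the symmetry, $y$ is decoupled from $(\delta,\tau)$ in this Hessian. In the variables $(\delta,\tau)$, take $\dot q$ in the direction of $b_0$. Since $\partial_\tau\partial_{b_0}\cF^\circ=2Q$, lemma~\ref{convex}(1) and \eqref{schur} give the lower bound $1/T$.

For $y$, proposition~\ref{estimates}(5) and \eqref{poincare} give
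\[
 \partial_y^2\cF^\circ=-2b_0\Re\sum{}'b_j\xi_j^{-2}=O\big(Q^2\sqrt{L/m}\big).
\]
Take $\dot e_j=b_j\Re(i/\xi_j)$. The mixed derivative is $2b_0\sum'b_j(\Re(i/\xi_j))^2$, which is at least $cQ^2$ by the same estimates. The denominator in \eqref{schur} is at most $CL^2Q^2+Cs_cm\bar b^2\le CL^2Q^2$. So $\partial_y^2\hat\cF\ge cQ^2/L^2$.

Smooth dependence on $\bx$ follows from uniqueness and the implicit function theorem.
\end{proof}

\section{The proof of theorem~\ref{MAIN}}

\subsection*{Existence}
Fix a good word, and write $W=W(\bw)$. Put $\by=\by^*(\bx)+\bt$, and let $\omega$ be the list of rotation angles of the ring blocks. It ranges over a torus. By proposition~\ref{nondegenerate}, we can choose $r=1/T$ so that, for $\bx\in\mathcal K$,
\[
 |\hat\cF-\Phi|\le\eta/10\ \text{ if }|\bt|\le2r,\qquad
 \frac{\partial\hat\cF}{\partial|\bt|}\ge1/T\ \text{ if }|\bt|=r .
\]
The variables $(\bx,\bt,\omega)$, with $\Phi(\bx)>W-\eta$ and $|\bt|<2r$, are coordinates on an open set $\mathcal P$ of symmetric positions and angles. The velocity of $(\bx,\bt)$ is comparable to $|\dot\bp|$ up to tame factors. With the growths $q(\bx,\by)$, the hypotheses of theorem~\ref{GLUE} hold. So we obtain a function $\cE$ with $|\cE-\Phi|\le\eta/5$ on $\mathcal P$, and with $\partial\cE/\partial|\bt|>0$ on $|\bt|=r$.

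Suppose $\cE$ has no critical point in the compact set
\[
 B=\{\Phi\ge W-\eta/2,\ |\bt|\le r\}.
\]
By a partition of unity, there is a smooth vector field near $B$ along which $\cE$ strictly increases, and which equals $\partial/\partial|\bt|$ on $|\bt|=r$. Choose $\bx_0$ with $\Phi(\bx_0)=W$, fix $\omega_0$, and follow the trajectories that start at the points $(\bx_0,\bt,\omega_0)$ with $|\bt|\le r$.

Along them $\cE\ge W-\eta/5$. So they never reach the set $\{\Phi=W-\eta/2\}$, on which $\cE\le W-3\eta/10$. Therefore each of them leaves $B$ in finite time, crossing $|\bt|=r$ transversally. The value of $\bt$ at the exit point defines a continuous retraction of a ball onto its boundary, which is impossible.

Thus $\cE$ has a critical point. By theorem~\ref{GLUE} and \eqref{genus}, it gives a genus-$g$ helicoid $M_\bw$ that contains $X\cup Z$.

\subsection*{Noncongruence}
Suppose a similarity maps $M_\bw$ to $M_{\bw'}$. On each surface, the curvature tends to $0$ as the distance to $Z$ tends to infinity, and it tends to that of $H_0$ along $Z$. No other vertical line lies in the surface. So the similarity preserves $Z$ and is an isometry. In particular it preserves vertical lines and the distance to $Z$.

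Consider the points far from $Z$ at which the slope of the tangent plane is at least $1$. They lie in the blocks, and each block contains some. So the isometry maps blocks to blocks, preserving their genus. It maps the two crowns, which are the outermost groups of blocks, to the two crowns. In a crown, it preserves or reverses the cyclic order of the ring blocks around the two catenoids.

So the cyclic sequence $\gamma_1,\dots,\gamma_m,\gamma_m,\dots,\gamma_1$, up to rotation and reversal, is determined by the similarity class of $M_\bw$. At most $4m\le g$ words give the same class. By lemma~\ref{good}, the number of classes is at least
\[
 1.465^{\,g/4}\,e^{-o(g)}.
\]
Since $1.1^4=1.4641<1.465$, this exceeds $1.1^g$ for large $g$. \qed

\appendix
\section{The genus-one helicoid}

Here we prove lemma~\ref{base} for $\iota=1$. In this appendix, $z$ is the coordinate on the rhombic torus $\mathbf T_t=\CC/(2\ZZ+(1+it)\ZZ)$, and $\wp_t$, $\zeta_t$, $\sigma_t$ are its Weierstrass functions. Let $a=a(t)\in(0,1)$ be the root of $\wp_t(a)=\pi/t-\zeta_t(1)$. Consider the Gauss map and height differential
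\[
 G_t=i\exp\big(2(a-1)\zeta_t(z)+2\zeta_t(1)z\big)\frac{\sigma_t(z-a)}{\sigma_t(z+a)},
 \qquad \omega_t=i\big(\wp_t(z)-\wp_t(a)\big)\,dz .
\]
Let $\Pi(t)$ be the real part of the integral of $G_t\omega_t$ over a cycle in the class of $1-it$. Since $G_t(-z)=-1/G_t(z)$, this is, up to sign, the period of $x_1$ on that cycle.

We use the following result of Ji, Liu, Xie and Yang \cite[theorem 1.5 and definition-theorem 11.8]{JLXY}. \emph{There is $t_0\in(0.85,0.9)$ with $\Pi(t_0)=0$ and $\Pi'(t_0)<-1$. The data $(G_{t_0},\omega_{t_0})$ on $\mathbf T_{t_0}\setminus\{0\}$ define a properly embedded minimal surface containing $X\cup Z$.} The symmetries of the surface correspond to $z\mapsto\pm\bar z$ and $z\mapsto-z$. We let $H_1$ be this surface, scaled and if necessary reflected so that it is asymptotic to $H_0$.

\begin{proof}[Proof of lemma~\ref{base}(1)]
Near the end, use the coordinate $w=2(1-a)(\zeta_t(z)+\wp_t(a)z)$. After the scaling, $x_3=\Im w$. Expanding at $z=0$ gives
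\[
 -\log G_t=\text{const}+w-\frac{p_0}w+O(w^{-3}),\qquad
 p_0=4(1-a)\int_a^1\big(\wp_t(a)-\wp_t(x)\big)\,dx .
\]
Since $\wp_t$ is decreasing on $(0,1)$, we have $p_0>0$. Integrate the Weierstrass formula by parts. The constants of integration are fixed by the fact that $X\cup Z$ lies in the surface. We find that the end is a graph whose derivatives converge to those of $\theta$, and that for large $\Re w$,
\[
 \log(x_1+ix_2)=w-\log2-p_0/w+O(w^{-2}).
\]
This expansion may be differentiated. Hence $u_*=\Im w-\arg(x_1+ix_2)$ has the stated form.
\end{proof}

\begin{proof}[Proof of lemma~\ref{base}(2)]
Let $u$ be a symmetric Jacobi field with $\|u\|_1<\infty$, and let $\phi$ be its normal component. By elliptic estimates, the derivatives of $u$ tend to $0$ at infinity.

Let $\nu$ be the unit normal. Following \cite{MoR}, consider the variation field $\phi\nu+\nabla\phi$, where the gradient is that of the spherical metric pulled back by $\nu$. Away from the finitely many branch points of $\nu$, this field is a branched minimal immersion with the same Gauss map $G$. So the variation fixes $G$ and changes $\omega$ by a holomorphic form $\dot\omega$. In the coordinate $w=\log G$ on the end, $\dot\omega/dw$ is a constant multiple of
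\[
 \phi_{ww}+\tanh(\Re w)\,\phi_w .
\]
On the end, $\phi=\pm u\tanh(\Re w)$, and the displayed expression vanishes for constant $u$. So it tends to $0$ at infinity. Thus $\dot\omega$ has at most a simple pole at the end. It is odd under $z\mapsto-z$, so it has no pole.

Cut off $\nabla\phi$ symmetrically near the branch points. This gives a smooth variation of the immersion, with parameter $\lambda$, that is minimal to first order in $\lambda$ and does not change the conformal structure near the end. By symmetry, the new conformal structure is that of a rhombic torus $\mathbf T_{t(\lambda)}$. The following statements hold modulo $\lambda^2$.
\begin{enumerate}[$\bullet$]
\item The height differential is $i(c\wp_t-c')\,dz$ with $c$ and $c'$ real. Its real periods vanish, so by the Legendre relation it equals $c\,\omega_t$.
\item The Gauss map has a simple zero at $a(t)$ and a simple pole at $-a(t)$, and its logarithm has a simple pole at $0$. So it equals $Ae^{B\zeta_t(z)+B'z}\sigma_t(z-a)/\sigma_t(z+a)$. Single-valuedness and continuity in $\lambda$ determine $B$ and $B'$, and the symmetry $z\mapsto-z$ determines $A$. Thus the Gauss map is $G_t$.
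\item The function $x_1$ is single-valued, so $\Pi(t)=0$.
\end{enumerate}
Since $\Pi'(t_0)\ne0$, we get $\dot t=0$. Since $\dot\omega$ has no pole, $\dot c=0$. So the Weierstrass data do not vary, and $\phi$ comes from a translation. No nonzero translation commutes with both $\rho_X$ and $\rho_Z$. Hence $u=0$.
\end{proof}

\end{document}
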